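\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{rema}[prop]{Remark}
\newtheorem{exam}[prop]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\renewcommand{\SS}{\mathbb{S}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\db}{\bar\partial}
\newcommand{\bangle}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\Index}{index}
\DeclareMathOperator{\Area}{area}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Rm}{Rm}

\title{On the index of minimal surfaces in the four-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

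\begin{document}

\begin{abstract}
We bound the Morse index of a closed minimal surface in $\SS^4$ from below in terms of its largest multiplicity and its normal Euler number. No assumption is made on genus or orientability.

The bound identifies the surfaces of least index: after the great sphere, which has index two, the next is the Veronese projective plane, and it is the only one of index five. Surfaces of index six are embedded. The same method shows that a conformally flat metric of positive scalar curvature on $\SS^4$ has no closed stable minimal surfaces. This proves the Lawson--Simons conjecture for immersed surfaces in conformal four-spheres.
\end{abstract}

\maketitle

\section{Introduction}

Let $X:\Sigma\to\SS^4$ be a minimal immersion of a closed connected surface, orientable or not, into the unit sphere. A great sphere has Morse index two \cite{Simons}. In every other case the normal components of the constant vectors of $\RR^5$ give
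\begin{equation}\label{eq:five}
\Index(\Sigma)\geq 5,
\end{equation}
see \cite{Simons,ElSoufi}. The Veronese embedding of $\RR P^2$ attains equality, and the Clifford torus in a great $\SS^3$ has index six.

In $\SS^3$, Urbano \cite{Urbano} proved that the Clifford torus is the unique orientable surface of least index after the great sphere; see \cite{Savo,Carlotto} for bounds involving the genus. In $\SS^4$ the index is understood for special classes of surfaces. Ejiri \cite{Ejiri} computed it for two-spheres, and Montiel--Urbano \cite{MontielUrbano} for orientable superminimal surfaces. Kusner--Wang \cite{KusnerWang} proved that a minimal torus has index at least six, with equality only for the Clifford torus. These results rely on holomorphic sections of the normal bundle, which need not exist in higher genus. To our knowledge, the equality case of \eqref{eq:five} has remained open.

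In this paper we settle it, by means of an estimate that holds for every topological type. We write $\chi$ for the Euler characteristic of $\Sigma$, $\chi^\perp$ for the Euler number of its normal bundle, and
\[
m=\max_{y\in\SS^4}\# X^{-1}(y)\geq 1
\]
for its largest multiplicity. Recall that a minimal surface is \emph{superminimal} if its curvature ellipse is everywhere a circle, possibly of radius zero.

\begin{theo}\label{theo:main}
Let $X:\Sigma\to\SS^4$ be a closed minimal immersion that is not superminimal. Then
\[
\Index(\Sigma)\geq 5+m+\tfrac12|\chi^\perp|.
\]
\end{theo}

The superminimal surfaces are covered by a direct Riemann--Roch count, which we recall in Section \ref{sec:super}. The identity behind Theorem \ref{theo:main} is conformally invariant, so it also applies to other metrics.

\begin{theo}\label{theo:conf}
Let $g$ be a metric on an open set $U\subset\SS^4$ that is conformal to the round metric. Let $X:\Sigma\to(U,g)$ be a closed minimal immersion, and assume that the scalar curvature of $g$ is positive along $X(\Sigma)$. Then
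\[
\Index(\Sigma)\geq m+\tfrac12|\chi^\perp|.
\]
\end{theo}

\begin{exam}\label{exam:sharp}
Both bounds are attained with $m=1$ and $\chi^\perp=0$. For Theorem \ref{theo:main}, take the Clifford torus. For Theorem \ref{theo:conf}, take a great sphere in a slice of $\SS^3\times\RR$, which has index one. Positivity of the scalar curvature cannot be weakened to non-negativity. Indeed, the product of $\SS^2$ with the hyperbolic plane is scalar-flat and conformal to the complement of a circle in $\SS^4$, and its spherical slices are stable.
\end{exam}

\subsection{Applications}

We begin with the equality case of \eqref{eq:five}.

\begin{theo}\label{theo:five}
A closed minimal immersion into $\SS^4$ of index at most five is either a great sphere or congruent to the Veronese embedding of $\RR P^2$.
\end{theo}
\begin{proof}
Since $m\geq1$, Theorem \ref{theo:main} shows that $X$ is superminimal. By Proposition \ref{prop:lowsuper}, the two listed surfaces are the only superminimal ones of index at most six.
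\end{proof}

In particular, the inequality of Kusner--Wang holds in every genus.

\begin{coro}\label{coro:six}
A closed orientable minimal surface in $\SS^4$ that is not a great sphere has index at least six.
\end{coro}

We also obtain information at index six. For oriented $\Sigma$, with positive orthonormal tangent frame $e_1,e_2$, set
\[
\Omega=\int_\Sigma X\wedge e_1\wedge e_2\in\Lambda^3\RR^5 .
\]
For example, $\Omega=0$ if the antipodal map restricts to an orientation-preserving symmetry of $\Sigma$.

\begin{theo}\label{theo:six}
A closed minimal immersion into $\SS^4$ of index six is an embedding with $\chi^\perp=0$. If it is also orientable with $\Omega=0$, then it is the Clifford torus in a great three-sphere.
\end{theo}
\begin{proof}
By Proposition \ref{prop:lowsuper}, $X$ is not superminimal. Theorem \ref{theo:main} then gives $m+\frac12|\chi^\perp|\leq1$, so $m=1$ and $\chi^\perp=0$. The second assertion is proven in Section \ref{sec:six}.
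\end{proof}

\begin{rema}
We have not been able to remove the hypothesis $\Omega=0$. Thus we do not prove that the Clifford torus is the only surface of index six.
\end{rema}

Finally, Lawson--Simons \cite{LawsonSimons} conjectured that a closed, simply connected, strictly $\frac14$-pinched manifold contains no closed stable minimal submanifolds. For minimal two-spheres this is known by work of Aminov \cite{Aminov} and Micallef--Moore \cite{MicallefMoore}. For surfaces of positive genus, positive isotropic curvature is known to force instability on a finite cover \cite{FraserSchoen,LiWang}, which does not decide the stability of the surface itself. Franz--Trinca \cite{FranzTrinca} studied $\delta$-pinched metrics conformal to the round $\SS^n$, and excluded stable submanifolds of dimension $2\leq k\leq n-\delta^{-1}$. For surfaces in $\SS^4$ this requires $\delta\geq\frac12$. We show that in this case no assumption on the sectional curvature is needed.

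\begin{theo}\label{theo:LS}
Let $g$ be a metric of positive scalar curvature on $\SS^4$ that is conformal to the round metric. Then no closed immersed minimal surface in $(\SS^4,g)$ is stable.
\end{theo}
\begin{proof}
Apply Theorem \ref{theo:conf} and use $m\geq1$.
\end{proof}

\subsection{Outline of the method}

Our model is the work of Chodosh--Maximo \cite{CM} on complete minimal surfaces in $\RR^3$. Ros \cite{Ros} had observed that the second variations of the three components of a harmonic $1$-form add up to zero. Hence the index is large when there are many such forms, unless their components are Jacobi fields. The idea of \cite{CM} is to enlarge the supply by allowing poles at the ends, of exactly the order that the second variation can tolerate, and to count these forms with the Riemann--Roch theorem.

A closed surface has no ends, and in codimension two we do not have Ros's identity. We deal with these two points as follows.

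First, we replace $1$-forms by spinors. We project stereographically to obtain $Y:\Sigma\to\RR^4=\HH$. A spinor is a function $\Psi:\Sigma\to\HH$, and we ask it to solve the Dirac equation of the generalized Weierstrass representation \cite{PeditPinkall,Taimanov}. The four test sections attached to $\Psi$ are
\[
s_q=(\Psi\, q\, Y)^\perp,\qquad q\in\{1,i,j,k\}.
\]
Let $P$ be the conformally invariant part of the second variation, defined in \eqref{eq:P}. We show that
\[
\sum_q P(s_q)=0 .
\]
This uses the complex form of the second variation due to Micallef \cite{Micallef} and Micallef--Wolfson \cite{MicallefWolfson}.

Second, we create ends. The Riemann--Roch count for smooth solutions is only $\frac12|\chi^\perp|$, which vanishes for every embedded orientable surface. However, we are free to put the origin of $\HH$ on the surface. The factor $Y$ then acts as a weight, and $\Psi$ may have a simple pole at each of the $m$ preimages of the origin. These are the points that become ends when $Y$ is inverted. The count rises to $m+\frac12|\chi^\perp|$, which is always positive.

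It remains to show that the $s_q$ cannot all lie in the kernel of $P$. In the round sphere this can only happen for superminimal surfaces.

\subsection{Organization}

Section \ref{sec:prelim} contains the second variation formula and the frame computations. We count spinors with poles in Section \ref{sec:poles}, and turn them into test sections in Section \ref{sec:test}. Theorems \ref{theo:main} and \ref{theo:conf} are proven for orientable surfaces in Section \ref{sec:proof} and for non-orientable ones in Section \ref{sec:nonor}. Section \ref{sec:super} treats superminimal surfaces, and Section \ref{sec:six} completes the proof of Theorem \ref{theo:six}.

\section{The second variation in codimension two}\label{sec:prelim}

\subsection{The conformally invariant part}

Let $X:\Sigma\to(U,g)$ be an immersion, with $g$ conformal to the round metric. Write $N$ for the normal bundle, $\nabla$ for its connection, $A$ for the second fundamental form, $\mathring A$ for its trace-free part, and $H=\tr A$. For a section $s$ of $N$ define
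\begin{equation}\label{eq:P}
P(s)=\int_\Sigma|\nabla s|^2-|\langle\mathring A,s\rangle|^2 .
\end{equation}
If $X$ is minimal, the second variation of area is
\begin{equation}\label{eq:Q}
Q(s)=P(s)-\int_\Sigma\sum_{l=1}^2\Rm(e_l,s,s,e_l),
\end{equation}
where $\Rm(u,v,v,u)$ is the sectional curvature when $u,v$ are orthonormal. By definition, $\Index(\Sigma)$ is the index of $Q$. Both forms extend to $W^{1,2}$ sections.

Replace $g$ by $\lambda^2g$. The map $s\mapsto\lambda^{-1}s$ is an isometry between the two normal bundles that preserves their connections, and the vector-valued form $\mathring A$ is unchanged. It follows that $P$ is unchanged. We always identify normal bundles in this way.

Choose a point outside $X(\Sigma)$, project stereographically from it, and then translate. This gives an immersion
\[
Y:\Sigma\to\RR^4=\HH,\qquad \#Y^{-1}(0)=m,
\]
and $g=\lambda^2g_{\RR^4}$ for a positive function $\lambda$. We may compute $P$ using $Y$ and the Euclidean metric, in which $Y$ is generally not minimal.

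\subsection{Quaternionic frames}\label{sec:frames}

From here through Section \ref{sec:proof} we assume that $\Sigma$ is oriented. In this subsection and the next, all quantities refer to the Euclidean metric.

Locally there are unit quaternion functions $a,b$ such that
\[
e_1=a\bar b,\qquad e_2=ai\bar b,\qquad e_3=aj\bar b,\qquad e_4=ak\bar b
\]
is a positive frame, with $e_1,e_2$ a positive tangent frame. They are unique up to multiplication on the right by unit complex functions. Every vector along $Y$ can be written as
\[
a(z+wj)\bar b,\qquad z,w\in\CC,
\]
where $z$ is its tangential and $w$ its normal component. In particular $dY=a\theta\bar b$, where $\theta$ is a $(1,0)$-form with $\theta\wedge\bar\theta=-2i\,dA$. Write
\[
\bar a\,da=i\alpha_0+\alpha_1j,\qquad \bar b\,db=i\beta_0+\beta_1j,
\]
with $\alpha_0,\beta_0$ real and $\alpha_1,\beta_1$ complex $1$-forms. Using $j\zeta=\bar\zeta j$ for $\zeta\in\CC$, we find
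\begin{align*}
\bar a\,d\big(a(z+wj)\bar b\big)\,b={}&dz+i(\alpha_0-\beta_0)z-\alpha_1\bar w+\bar\beta_1w\\
&+\big(dw+i(\alpha_0+\beta_0)w+\alpha_1\bar z-\beta_1z\big)j .
\end{align*}
Thus the tangent and normal connections are $d+i(\alpha_0-\beta_0)$ and $d+i(\alpha_0+\beta_0)$, and $A(\cdot,z)=\alpha_1\bar z-\beta_1z$. Since $A$ is symmetric, there are complex functions $\phi_\pm,h$ with
\begin{equation}\label{eq:ab}
\alpha_1=\phi_-\bar\theta+h\theta,\qquad \beta_1=-\phi_+\theta-h\bar\theta,\qquad \mathring A=\phi_+\theta^2+\phi_-\bar\theta^2 .
\end{equation}

The lines $a\CC\subset\HH$ do not depend on the choice of frame. They form a complex line bundle $L$ over $\Sigma$. Writing its sections as $a\psi$, we give it the connection $\nabla\psi=d\psi+i\alpha_0\psi$, obtained by orthogonal projection of $d$.

We say that a connection $d+i\omega$ has curvature $\kappa$ if $d\omega=-\kappa\,dA$. The bundle then has degree $\frac1{2\pi}\int\kappa$. The Maurer--Cartan equations give $i\,d\alpha_0=\alpha_1\wedge\bar\alpha_1$ and $i\,d\beta_0=\beta_1\wedge\bar\beta_1$. Hence the curvatures of $T\Sigma$, $N$ and $L$ are
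\begin{equation}\label{eq:curv}
K=4|h|^2-2|\phi_+|^2-2|\phi_-|^2,\qquad K^\perp=2|\phi_+|^2-2|\phi_-|^2,\qquad K_L=2|h|^2-2|\phi_-|^2 .
\end{equation}
Since $2K_L=K+K^\perp$, we have
\begin{equation}\label{eq:deg}
\deg L=\tfrac12(\chi+\chi^\perp).
\end{equation}
A reflection of the ambient space interchanges $|\phi_+|$ and $|\phi_-|$ and changes the sign of $\chi^\perp$.

\subsection{The form $P$ in a frame}

For a section $\sigma$ of one of these line bundles, or of a tensor product of them and their duals, write
\[
\nabla\sigma=(\partial\sigma)\,\theta+(\db\sigma)\,\bar\theta .
\]
Then $\Delta=4\partial\db$ on functions. If the bundle has curvature $\kappa$, then
\begin{equation}\label{eq:comm}
\partial\db\sigma-\db\partial\sigma=\tfrac12\kappa\sigma .
\end{equation}
The next formula is a version of those in \cite{Micallef,MicallefWolfson}.

\begin{lemm}\label{lemm:P}
If $s\in W^{1,2}$ has normal component $w$, then
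\begin{equation}\label{eq:Pw}
P(s)=4\int_\Sigma|\partial w|^2-|\phi_+|^2|w|^2-\re(\phi_+\phi_-\bar w^2).
\end{equation}
Sections in the kernel of $P$ are smooth and satisfy
\begin{equation}\label{eq:EL}
\db\partial w+|\phi_+|^2w+\phi_+\phi_-\bar w=0 .
\end{equation}
\end{lemm}
\begin{proof}
By density we may assume $s$ is smooth. We have $|\nabla s|^2=2|\partial w|^2+2|\db w|^2$. Integrating by parts and using \eqref{eq:comm} gives
\[
\int_\Sigma|\nabla s|^2=\int_\Sigma4|\partial w|^2-K^\perp|w|^2 .
\]
By \eqref{eq:ab}, $\langle\mathring A,s\rangle=\re\big((\bar w\phi_++w\bar\phi_-)\theta^2\big)$, so
\[
|\langle\mathring A,s\rangle|^2=2(|\phi_+|^2+|\phi_-|^2)|w|^2+4\re(\phi_+\phi_-\bar w^2).
\]
Together with \eqref{eq:curv}, this proves \eqref{eq:Pw}. Equation \eqref{eq:EL} is its Euler--Lagrange equation, which is elliptic.
\end{proof}

\subsection{Minimal surfaces in the round sphere}\label{sec:round}

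Suppose now that $g$ is round and $X$ is minimal. Then $Q(s)=P(s)-2\int|s|^2$, so
\begin{equation}\label{eq:indQP}
\Index(\Sigma)\geq\Index(P)+\dim\ker P .
\end{equation}
For $v\in\RR^5$, let $v^\perp$ be the projection of $v$ to $N$. These sections lie in $\ker P$ by \cite{Simons}.

\begin{lemm}\label{lemm:E}
If $X$ is not totally geodesic, then $E=\{v^\perp:v\in\RR^5\}$ has dimension five.
\end{lemm}
\begin{proof}
Suppose $v\neq0$ and $v^\perp\equiv0$. Then $f=\bangle{X,v}$ is not identically zero, since otherwise $v$ would be normal. It satisfies $\nabla^2f=-f\,X^*g$. By Obata's theorem \cite{Obata}, $\Sigma$ has curvature one, so $A=0$ by the Gauss equation.
\end{proof}

The inequality \eqref{eq:indQP} and Lemma \ref{lemm:E} do not use orientability.

In the $g$-orthonormal normal frame $\lambda^{-1}e_3,\lambda^{-1}e_4$, the second fundamental form of $X$ is $\lambda(\phi_+\theta^2+\phi_-\bar\theta^2)$. By the Codazzi equation its $(2,0)$-part is holomorphic, that is,
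\begin{equation}\label{eq:codazzi}
\db(\lambda\phi_+)=0,\qquad \db(\lambda\bar\phi_-)=0 .
\end{equation}
So each of $\phi_\pm$ either vanishes identically or has isolated zeros. The curvature ellipse is a circle exactly where $\phi_+\phi_-=0$. Hence $X$ is superminimal if and only if $\phi_+\equiv0$ or $\phi_-\equiv0$.

Let $K_g$ be the Gauss curvature of $X^*g$. The Gauss equation gives $\lambda^2K_g=\lambda^2-2|\phi_+|^2-2|\phi_-|^2$, while $\lambda^2K_g=K-\Delta\log\lambda$. By \eqref{eq:curv},
\begin{equation}\label{eq:lambda}
\Delta\log\lambda=4|h|^2-\lambda^2 ,
\end{equation}
where $\Delta$ is the Laplacian of the metric induced by $Y$.

\section{Spinors with poles}\label{sec:poles}

Let $Y^{-1}(0)=\{x_1,\dots,x_m\}$. Any $\HH$-valued function can be written as
\[
\Psi=a(\psi_1+\psi_2j),
\]
where $a\psi_1$ and $a\psi_2$ are sections of $L$.

We define $\sH$ to be the real vector space of smooth functions $\Psi:\Sigma\setminus\{x_1,\dots,x_m\}\to\HH$ such that
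\begin{equation}\label{eq:dirac}
\partial\psi_1=\partial\psi_2=0,
\end{equation}
and such that $\psi_1,\psi_2$ have at most simple poles. The latter means that $\bar\zeta\psi_1$ and $\bar\zeta\psi_2$ extend smoothly across each $x_l$, where $\zeta$ is a holomorphic coordinate centered at $x_l$.

\begin{prop}\label{prop:dim}
We have $\dim_\RR\sH\geq4\left(m-\frac12\chi^\perp\right)$. A nonzero element of $\sH$ has only finitely many zeros.
\end{prop}
\begin{proof}
The conjugates of $\psi_1,\psi_2$ are arbitrary meromorphic sections of the conjugate bundle $\bar L$, with at most simple poles at the $x_l$ and no other poles. By \eqref{eq:deg} and Riemann--Roch, the space of such sections has complex dimension at least
\[
-\tfrac12(\chi+\chi^\perp)+m+\tfrac12\chi=m-\tfrac12\chi^\perp .
\]
The space $\sH$ consists of two copies of it.
\end{proof}

\section{Test sections}\label{sec:test}

For $\Psi\in\sH$ and a constant $q\in\HH$, let $s_q$ be the normal part of the vector field $\Psi qY$. It depends $\RR$-linearly on $\Psi$ and on $q$. Sums over $q$ always run over $\{1,i,j,k\}$.

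We first compute the derivatives of this vector field. Put
\[
c=qYb=c_1+c_2j,\qquad u=qa=u_1+u_2j .
\]
Then $\Psi qY=a(\psi_1+\psi_2j)c\,\bar b$ has components
\begin{equation}\label{eq:zw}
z=\psi_1c_1-\psi_2\bar c_2,\qquad w=\psi_1c_2+\psi_2\bar c_1 .
\end{equation}
Since $dc=c(i\beta_0+\beta_1j)+u\theta$, we have
\[
dc_1=i\beta_0c_1-\bar\beta_1c_2+u_1\theta,\qquad dc_2=-i\beta_0c_2+\beta_1c_1+u_2\bar\theta .
\]
Differentiating \eqref{eq:zw} therefore gives
\begin{align*}
\nabla w&=(\nabla\psi_1)c_2+(\nabla\psi_2)\bar c_1+\beta_1z+(\psi_1u_2+\psi_2\bar u_1)\,\bar\theta,\\
\nabla z&=(\nabla\psi_1)c_1-(\nabla\psi_2)\bar c_2-\bar\beta_1w+(\psi_1u_1-\psi_2\bar u_2)\,\theta .
\end{align*}
The last term in each line comes from differentiating the weight $Y$. It does not contribute to $\partial w$ or to $\db z$, and neither does the mean curvature. Indeed, \eqref{eq:ab} and \eqref{eq:dirac} yield
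\begin{equation}\label{eq:key}
\partial w=-\phi_+z,\qquad \db z=(\db\psi_1)c_1-(\db\psi_2)\bar c_2+\bar\phi_+w .
\end{equation}

\begin{prop}\label{prop:trace}
For $\Psi\in\sH$, the sections $s_q$ extend to Lipschitz sections over $\Sigma$. They satisfy
\begin{equation}\label{eq:frame}
\sum_qs_q\otimes s_q=|\Psi|^2|Y|^2\,\mathrm{Id}_N
\end{equation}
away from the poles, and
\begin{equation}\label{eq:trace}
\sum_qP(s_q)=0 .
\end{equation}
\end{prop}
\begin{proof}
Work near $x_l$, with a smooth frame and a holomorphic coordinate $\zeta$ such that $\theta=d\zeta$ at $x_l$. Since $Y(x_l)=0$, we have $\bar aYb=\zeta+O(|\zeta|^2)$. Hence $c=u(x_l)\zeta+O(|\zeta|^2)$, that is,
\[
\bar c_1=\bar u_1(x_l)\bar\zeta+O(|\zeta|^2),\qquad c_2=u_2(x_l)\bar\zeta+O(|\zeta|^2),
\]
with smooth remainders. By \eqref{eq:zw}, $w=\mathrm{const}+r/\bar\zeta$, where $r$ is smooth and $r=O(|\zeta|^2)$. This function is Lipschitz.

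The four vectors $\Psi qY$ are mutually orthogonal and have length $|\Psi||Y|$. This proves \eqref{eq:frame}, and shows that
\[
\sum_q|z|^2=\sum_q|w|^2=2|\Psi|^2|Y|^2,\qquad\sum_qw^2=0 .
\]
By \eqref{eq:key}, the integrand of \eqref{eq:Pw} is
\[
|\phi_+|^2(|z|^2-|w|^2)-\re(\phi_+\phi_-\bar w^2),
\]
and its sum over $q$ vanishes pointwise.
\end{proof}

Next we rule out the borderline case.

\begin{prop}\label{prop:rigid}
Suppose that $X$ is minimal in the round sphere and that $\phi_+\not\equiv0$. If $\Psi\in\sH$ and $s_q\in\ker P$ for all $q$, then $\Psi=0$.
\end{prop}
\begin{proof}
Suppose $\Psi\neq0$. We work in a disk on which $\phi_+$, $Y$ and $\Psi$ do not vanish. Set $\gamma=\db\log\lambda$, so that $\db\phi_+=-\gamma\phi_+$ by \eqref{eq:codazzi}. Substituting \eqref{eq:key} into \eqref{eq:EL} and dividing by $\phi_+$, we obtain
\[
(\db\psi_1)c_1-(\db\psi_2)\bar c_2=\gamma z+\phi_-\bar w .
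\]
This holds for all $q\in\HH$. At a fixed point, $(c_1,\bar c_2)$ takes every value in $\CC^2$ as $q$ varies. So we may insert \eqref{eq:zw} and compare coefficients:
\begin{equation}\label{eq:parallel}
\db\psi_1=\gamma\psi_1+\phi_-\bar\psi_2,\qquad \db\psi_2=\gamma\psi_2-\phi_-\bar\psi_1 .
\end{equation}

Let $\rho=|\psi_1|^2+|\psi_2|^2$. The vectors $(\psi_1,\psi_2)$ and $(\bar\psi_2,-\bar\psi_1)$ are orthogonal in $\CC^2$. Hence \eqref{eq:dirac} and \eqref{eq:parallel} give
\[
\db\rho=\gamma\rho,\qquad |\db\psi_1|^2+|\db\psi_2|^2=(|\gamma|^2+|\phi_-|^2)\rho .
\]
The first equation says that $\rho$ is a constant multiple of $\lambda$.

On the other hand, \eqref{eq:comm}, \eqref{eq:curv} and \eqref{eq:dirac} give $\partial\db\psi_l=(|h|^2-|\phi_-|^2)\psi_l$. Therefore
\[
\partial\db\rho=\sum_{l=1}^2\left(\bar\psi_l\,\partial\db\psi_l+|\db\psi_l|^2\right)=(|h|^2+|\gamma|^2)\rho ,
\]
and so $\Delta\log\rho=4|h|^2$. It follows that $\Delta\log\lambda=4|h|^2$, which contradicts \eqref{eq:lambda}.
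\end{proof}

\section{Proof of Theorems \ref{theo:main} and \ref{theo:conf} for orientable surfaces}\label{sec:proof}

After a reflection of $\SS^4$ we may assume that $\chi^\perp\leq0$. Put $n=m+\frac12|\chi^\perp|$, so that $\dim_\RR\sH\geq4n$ by Proposition \ref{prop:dim}.

Let $B$ be either $P$ or $Q$, and let $W$ be the span of its $L^2$-eigensections with negative eigenvalue. Requiring that the four sections $s_q$ be orthogonal to $W$ imposes $4\dim W$ real linear conditions on $\Psi$. Thus:
\begin{equation}\label{eq:count}
\text{if }\Index(B)<n,\text{ there is }\Psi\in\sH\setminus\{0\}\text{ with }s_q\perp W\text{ for all }q.
\end{equation}
For such a $\Psi$ we have $B(s_q)\geq0$, with equality only if $s_q\in\ker B$.

\begin{proof}[Proof of Theorem \ref{theo:main}]
Suppose that $\Index(P)<n$, and take $\Psi$ from \eqref{eq:count} with $B=P$. By \eqref{eq:trace}, every $s_q$ lies in $\ker P$. Since $X$ is not superminimal, $\phi_+\not\equiv0$, and this contradicts Proposition \ref{prop:rigid}. Hence $\Index(P)\geq n$. Now \eqref{eq:indQP} and Lemma \ref{lemm:E} give $\Index(\Sigma)\geq n+5$.
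\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:conf}]
Let $R$ be the scalar curvature of $g$, and let $S=\frac12(\mathrm{Ric}-\frac R6g)$ be its Schouten tensor, so that $\tr S=R/6$. The Weyl tensor vanishes. So the sectional curvature of the plane spanned by orthonormal vectors $u,v$ is $S(u,u)+S(v,v)$, and the four mixed tangent--normal sectional curvatures add up to $2\tr S=R/3$. By \eqref{eq:Q}, \eqref{eq:frame} and \eqref{eq:trace},
\[
\sum_qQ(s_q)=-\frac13\int_\Sigma R\,|\Psi|^2|Y|^2\,dA_g<0
\]
for every nonzero $\Psi\in\sH$. If $\Index(Q)<n$, this contradicts \eqref{eq:count} with $B=Q$.
\end{proof}

\section{Non-orientable surfaces}\label{sec:nonor}

Suppose that $\Sigma$ is not orientable. Let $\hat\Sigma\to\Sigma$ be the oriented double cover, with deck involution $\tau$. The orientation of $\SS^4$ orients the normal bundle of $\hat\Sigma$, and its Euler number is $2\chi^\perp$. The origin has $2m$ preimages in $\hat\Sigma$. As before, we assume $\chi^\perp\leq0$. By Proposition \ref{prop:dim}, the space $\hat\sH$ associated with $\hat\Sigma$ has dimension at least $8n$.

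\begin{lemm}\label{lemm:even}
The $\tau$-invariant elements of $\hat\sH$ form a space of dimension at least $4n$.
\end{lemm}
\begin{proof}
Reversing the orientation of the surface replaces the frame $(a,b)$ by $(aj,bj)$. This replaces
\[
\theta,\quad\alpha_0,\quad(\psi_1,\psi_2)\qquad\text{by}\qquad\bar\theta,\quad-\alpha_0,\quad(\bar\psi_2,-\bar\psi_1).
\]
So neither \eqref{eq:dirac} nor the condition on the poles depends on the orientation. Hence $\Psi\mapsto\Psi\circ\tau$ is an involution of $\hat\sH$.

The function $J=ai\bar a=e_2\bar e_1$ is globally defined on $\hat\Sigma$, and $J\circ\tau=-J$. Left multiplication by $J$ sends $(\psi_1,\psi_2)$ to $(i\psi_1,i\psi_2)$, so it is an automorphism of $\hat\sH$. It interchanges the invariant and anti-invariant subspaces, which therefore have the same dimension.
\end{proof}

If $\Psi$ is invariant, then so is $\Psi qY$, and the sections $s_q$ descend to $\Sigma$. They satisfy \eqref{eq:frame} and \eqref{eq:trace} there, since integrals over $\hat\Sigma$ are twice those over $\Sigma$. An element of $\ker P$ on $\Sigma$ lifts to a solution of \eqref{eq:EL} on $\hat\Sigma$, so Proposition \ref{prop:rigid} still applies. The proofs in Section \ref{sec:proof} now go through with the space of Lemma \ref{lemm:even} in place of $\sH$. This completes the proof of Theorems \ref{theo:main} and \ref{theo:conf}.

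\section{Superminimal surfaces}\label{sec:super}

In the last two sections $g$ is the round metric. On an oriented surface, $I$ denotes rotation of $N$ by $\pi/2$.

We will use two standard facts about M\"obius transformations $F$ of $\SS^4$; see \cite{Hersch,LiYau}. First, if $X$ is minimal, conformal invariance of $\int(1+\frac14|H|^2)$ gives
\begin{equation}\label{eq:LY}
\int_\Sigma|\nabla(F\circ X)|^2=2\Area(F\circ X)\leq2\Area(X).
\end{equation}
Second, if $\mu$ is a signed measure on $\Sigma$ with smooth density and $\mu(\Sigma)\neq0$, then
\begin{equation}\label{eq:Hersch}
\int_\Sigma F\circ X\,d\mu=0\quad\text{for some }F .
\end{equation}
Positivity of $\mu$ is not needed here. To see this, let $F_p(x)=p+(1-|p|^2)\frac{x+p}{|x+p|^2}$ for $p$ in the open unit ball of $\RR^5$. The map $p\mapsto\int F_p\circ X\,d\mu$ extends continuously to the closed ball, with boundary values $\mu(\Sigma)p$. It therefore has an interior zero.

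The following count is known for orientable surfaces, where it is an equality \cite{Ejiri,MontielUrbano}.

\begin{lemm}\label{lemm:super}
If $X$ is superminimal, then
\[
\frac{\Area(\Sigma)}{2\pi}=|\chi^\perp|+\chi\qquad\text{and}\qquad\Index(\Sigma)\geq\frac{\Area(\Sigma)}\pi-\chi .
\]
\end{lemm}
\begin{proof}
Assume first that $\Sigma$ is oriented. After a reflection, $\phi_+\equiv0$. By \eqref{eq:curv} and the Gauss equation, $K_g\,dA_g=dA_g+K^\perp dA$ and $K^\perp\leq0$. Integrating gives the first formula.

By \eqref{eq:Pw}, $\ker P$ consists of the solutions of $\partial w=0$. By Riemann--Roch, its real dimension is at least $2|\chi^\perp|+\chi$. Now use \eqref{eq:indQP}.

If $\Sigma$ is not orientable, apply this to $\hat\Sigma$. There $I$ preserves $\ker P$ and interchanges its $\tau$-invariant and anti-invariant parts. So half of the kernel descends to $\Sigma$.
\end{proof}

\begin{prop}\label{prop:lowsuper}
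A superminimal immersion of index at most six is either a great sphere, of index two, or congruent to the Veronese embedding of $\RR P^2$, of index five.
\end{prop}
\begin{proof}
Suppose that $X$ is not totally geodesic. The monotonicity formula gives $\Area(\Sigma)>4\pi$. By Lemma \ref{lemm:super}, $d=\Area(\Sigma)/2\pi$ is an integer with
\[
d\geq3,\qquad 2d-\chi\leq6 .
\]
Moreover $\chi^\perp$ is even, because $w_2(N)=w_1(\Sigma)^2+w_2(\Sigma)=0$. Hence $d\equiv\chi$ modulo two.

A minimal two-sphere in $\SS^4$ that is not totally geodesic has area at least $12\pi$, by Calabi \cite{Calabi}. This rules out $\chi=2$. The only remaining possibility is $d=3$ and $\chi=1$. Thus $\Sigma=\RR P^2$ has area $6\pi$.

To identify $X$ we follow Li--Yau \cite{LiYau}. The induced metric is conformal to a metric $g_0$ of curvature $\frac13$, which has area $6\pi$ and first eigenvalue $2$. By \eqref{eq:Hersch}, choose $u=F\circ X$ with mean zero for $g_0$. Then \eqref{eq:LY} gives
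\[
12\pi=2\int|u|^2\,dA_{g_0}\leq\int|\nabla u|^2\leq12\pi .
\]
So $\Delta_{g_0}u=-2u$ and $|\nabla u|^2_{g_0}=2$. As $u$ is conformal, it is an isometric minimal immersion of $g_0$. It is therefore the Veronese surface \cite{Calabi}.

The conformal factor of $F^{-1}$ is a constant multiple of $(1+\bangle{v,x})^{-1}$ for some $v\in\RR^5$. Since both $u$ and $F^{-1}\circ u$ are minimal, $v^\perp=0$ along $u$. By Lemma \ref{lemm:E}, $v=0$, so $F$ is an isometry.

Finally we recall the index of the Veronese surface. On its double cover, $N$ is the homogeneous line bundle of degree $\pm4$ over the sphere of curvature $\frac13$, and $|\bangle{A,s}|^2=\frac23|s|^2$. The connection Laplacian has eigenvalues $\frac13(\ell(\ell+1)-4)$ for $\ell\geq2$, with complex multiplicity $2\ell+1$. Hence $Q$ has the eigenvalue $-2$ with real multiplicity ten, and its next eigenvalue is $0$. As in Lemma \ref{lemm:super}, exactly half of the first eigenspace descends to $\RR P^2$.
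\end{proof}

\section{On surfaces of index six}\label{sec:six}

Suppose that $\Sigma$ is oriented, $\Index(\Sigma)=6$ and $\Omega=0$. We combine Micallef's rotation of constant vectors \cite{Micallef} with the balancing argument of Urbano \cite{Urbano}.

We already know that $X$ is an embedding and is not superminimal, so $\Index(P)\geq1$ by Section \ref{sec:proof}. Since $E\subset\ker P$, the negative space of $Q$ is $\RR f\oplus E$, where $f$ is an eigensection of $P$ with negative eigenvalue. Thus
\begin{equation}\label{eq:gap}
P(s)\geq0\quad\text{if }s\perp f,\qquad P(s)\geq2\int_\Sigma|s|^2\quad\text{if }s\perp\RR f\oplus E .
\end{equation}

\subsection{Rotating the constant vectors}

Let $v_0,\dots,v_4$ be an orthonormal basis of $\RR^5$. The rotation $I$ is parallel, and both $\sum_l|\bangle{A,v_l^\perp}|^2$ and $\sum_l|\bangle{A,Iv_l^\perp}|^2$ equal $|A|^2$. Hence
\begin{equation}\label{eq:rot}
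\sum_{l=0}^4P(Iv_l^\perp)=\sum_{l=0}^4P(v_l^\perp)=0 .
\end{equation}

\begin{rema}
Identity \eqref{eq:rot} gives a short second proof of Corollary \ref{coro:six}. If the index were five, then $P\geq0$ with kernel $E$, and \eqref{eq:rot} would make $I$ a complex structure on a five-dimensional space. This argument is not available for non-orientable surfaces.
\end{rema}

For $v,v'\in\RR^5$ we have $\bangle{Iv^\perp,v'^\perp}=\pm\det(X,e_1,e_2,v,v')$, with a fixed sign. So $\Omega=0$ says exactly that $IE\perp E$.

Choose the basis so that $Iv_l^\perp\perp f$ for $l=1,\dots,4$, and put $s=Iv_0^\perp$. Note that $|s|\leq1$ and $\sum_{l=0}^4|v_l^\perp|^2=2$. By \eqref{eq:gap} and \eqref{eq:rot},
\begin{equation}\label{eq:neg}
P(s)\leq-2\int_\Sigma(2-|s|^2)\leq-2\Area(\Sigma).
\end{equation}

\subsection{Balancing}

By \eqref{eq:gap} and \eqref{eq:neg}, the measure $\bangle{s,f}dA_g$ has nonzero total mass. So \eqref{eq:Hersch} provides $u=F\circ X=(u_0,\dots,u_4)$ with $u_ls\perp f$ for every $l$. Using $|u|=1$ together with \eqref{eq:gap}, \eqref{eq:neg} and \eqref{eq:LY}, we find
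\[
0\leq\sum_{l=0}^4P(u_ls)=P(s)+\int_\Sigma|\nabla u|^2|s|^2\leq-2\Area(\Sigma)+2\Area(\Sigma)=0 .
\]
Equality in \eqref{eq:neg} forces $|v_0^\perp|\equiv1$. Hence $\Sigma$ lies in the great three-sphere orthogonal to $v_0$.

The form $Q$ now splits into the second variation in $\SS^3$ and the form $\int|\nabla\varphi|^2-2\varphi^2$ on sections $\varphi v_0$. The latter is negative on constants, so $\Sigma$ has index at most five in $\SS^3$. Urbano's theorem \cite{Urbano} states that a closed orientable minimal surface in $\SS^3$ of index at most five is a great sphere or the Clifford torus. A great sphere has index two in $\SS^4$, so $\Sigma$ is the Clifford torus. This finishes the proof of Theorem \ref{theo:six}.

\end{document}
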